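# Morse Index and Energy for the Self-Dual Abelian Higgs Equations on Surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** On a closed surface the self-dual abelian Higgs functional has critical points other than vortices, and those with non-zero Higgs field are known to be unstable. We show that their Morse index is comparable to their energy, uniformly in the line bundle and as the length scale tends to zero. For solutions of bounded index we determine the optimal constant. We also show that on the plane every solution with bounded curvature, non-zero Higgs field and finite Morse index satisfies the first order vortex equations, whether or not its energy is finite.

## §1. Introduction

In several geometric variational problems a bound on the Morse index of a critical point forces a bound on its size. This is the case for minimal surfaces in three-manifolds of positive scalar curvature [CKM], and for the Allen–Cahn equation on the plane [WW]. Here we settle the corresponding question for the self-dual abelian Higgs equations in two dimensions.

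Let $X$ be a connected oriented Riemannian surface and $L\to X$ a Hermitian line bundle. For a unitary connection $A$, a section $u$ and a parameter $\varepsilon>0$, set
$$E_\varepsilon(A,u)=\int_X \varepsilon^2|F_A|^2+|\nabla_Au|^2+\frac{(1-|u|^2)^2}{4\varepsilon^2}.$$
By a *solution* we mean a smooth solution of the Euler–Lagrange equations. If $X$ is closed and $L$ has degree $d$, then $E_\varepsilon\ge 2\pi|d|$. Equality holds for the vortices and antivortices, which satisfy first order equations ([B], [GP]). We call a solution *non-minimal* if $u\not\equiv0$ and it is neither a vortex nor an antivortex.

Taubes [T1] proved that the plane carries no non-minimal solutions of finite energy. On closed surfaces they do exist ([PS], [NO]). Adapting the method of Bourguignon and Lawson [BL], Cheng [C] showed that they are unstable on the round sphere and on flat tori. Nagy and Oliveira removed the restriction on the surface.

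**Theorem A [NO].** *Every non-minimal solution on a closed surface is unstable.*

Testing the second variation on solutions of the linearized vortex equations gives $|d|+1$ negative directions (see Lemma 2.6). This count cannot detect the energy, because vortices and antivortices cancel in the degree. For $d=0$ it gives a single direction, however large the energy may be. To our knowledge no lower bound for the index in terms of the energy has been available. Our main result gives one, of the optimal order.

**Theorem B (3.8, 3.9).** *There is a universal constant $C$ with the following property. For every closed $X$ there are $\varepsilon_0>0$ and an integer $m\geq 0$ such that each non-minimal solution with $\varepsilon\le\varepsilon_0$, on any line bundle over $X$, satisfies*
$$C^{-1}\operatorname{ind}(A,u)\ \le\ E_\varepsilon(A,u)\ \le\ C\,\big(\operatorname{ind}(A,u)+m\big).$$
*If $X$ has non-negative curvature, then $m=0$.*

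For these solutions, the energy bound assumed in the compactness theory of [PS] can therefore be replaced by an index bound. When the index is bounded we obtain the best constant.

**Theorem C (4.1, 4.2).** *Let $X$ be closed and let $\varepsilon_n\to0$. If $(A_n,u_n)$ are non-minimal solutions of index at most $I$ on a bundle of degree $d$, then*
$$\limsup E_{\varepsilon_n}(A_n,u_n)\le 4\pi I-2\pi|d| .$$
*Equality is attained, with $I=|d|+1$, on every $X$ of genus greater than $|d|$.*

The method also allows us to replace finite energy by finite index in the theorem of Taubes. Stable entire solutions have been studied, under energy growth conditions, by Badran [Ba].

**Theorem D (4.3).** *A solution on $\mathbb R^2$ with $F_A$ bounded, $u\not\equiv0$ and finite Morse index is a vortex or an antivortex.*

The difficulty is that instability is not a local property. A non-minimal solution may consist of clusters of vortices and of antivortices lying far apart, each of which looks stable. Near each antivortex cluster we construct an approximate element of the *cokernel* of the linearized vortex operator. The index theorem then supplies as many approximate elements of the kernel, and a weighted estimate shows that these are directions of instability.

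Section 2 contains the definitions and pointwise estimates. Theorem B is proved in Section 3, and Theorems C and D in Section 4.

## §2. Definitions and Basic Properties of Non-minimal Solutions

Multiplying the metric by $\varepsilon^{-2}$ turns $E_\varepsilon$ into $E=E_1$. From now on we use the rescaled metric, and write $K$ for its Gauss curvature. The Laplacian $\Delta=d^*d$ is non-negative, and $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2$.

Let $T$ be the tangent bundle, regarded as a Hermitian line bundle. Let $M$ be any Hermitian line bundle with a unitary connection, and put $b_M=*iF_M$, so that $b_T=K$. In an oriented orthonormal frame set $\nabla_\pm=\nabla_1\pm i\nabla_2$. These operators map sections of $M$ to sections of $M\otimes T^{\pm1}$, and satisfy
$$\nabla_\pm^*=-\nabla_\mp,\qquad -\nabla_\mp\nabla_\pm=\nabla^*\nabla\mp b_M .\tag{2.1}$$

For a pair $(A,u)$ we write
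$$b=*iF_A,\quad w=\tfrac12(1-|u|^2),\quad f=w-b,\quad h=w+b,\quad \beta=\nabla_+u,\quad\gamma=\nabla_-u .$$
The pair is a *vortex* if $f=0$ and $\beta=0$, and an *antivortex* if $h=0$ and $\gamma=0$. Reversing the orientation exchanges $(f,\beta)$ with $(h,\gamma)$ and changes the sign of $d$. The energy density is $\frac12(f^2+|\beta|^2+h^2+|\gamma|^2)$. On a closed surface (2.1) gives the Bogomolny identity
$$E=2\pi d+\|f\|^2+\|\beta\|^2 .\tag{2.2}$$

We record a variation $(\nabla-ita,\,u+t\varphi)$ as the section $\xi=(\varphi,\alpha)$ of $L\oplus T$, where $\alpha=-i(a_1+ia_2)$. Variations are smooth and compactly supported. At a solution, let $H(\xi)$ be the coefficient of $t^2$ in the energy. The *Morse index* $\operatorname{ind}(A,u)$ is the supremum of the dimensions of the real subspaces on which $H$ is negative definite.

**Definition 2.1.** Define a complex linear operator from sections of $L\oplus T$ to sections of $(L\otimes T)\oplus\mathbb C$ by
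$$D\xi=(D_1\xi,D_2\xi)=(\nabla_+\varphi+u\alpha,\ -\nabla_-\alpha-\bar u\varphi),$$
and define Hermitian forms
$$P(\xi)=\|D\xi\|^2+\int f|\varphi|^2,\qquad Q(\xi)=\|D\xi\|^2-\int f|\varphi|^2=2\|D\xi\|^2-P(\xi).$$

The adjoint is $D^*(y_1,y_2)=(-\nabla_-y_1-uy_2,\ \bar uy_1+\nabla_+y_2)$. Under the variation $\xi$,
$$\beta\mapsto\beta+tD_1\xi+t^2\alpha\varphi,\qquad f\mapsto f+t\operatorname{Re}D_2\xi-\tfrac12t^2|\varphi|^2 .$$
The identity (2.2) also holds for compactly supported changes of the energy on the plane. Hence the Euler–Lagrange equations are $D^*(\beta,f)=0$. Written out for both orientations, they are
$$\nabla_-\beta=-fu,\quad\nabla_+f=-\bar u\beta,\qquad\nabla_+\gamma=-hu,\quad\nabla_-h=-\bar u\gamma .\tag{2.3}$$
The second variation is
$$H(\xi)=Q(\xi)-\|\operatorname{Im}D_2\xi\|^2+2\operatorname{Re}\langle\alpha\varphi,\beta\rangle .\tag{2.4}$$
From (2.1) and (2.3) we obtain $\nabla^*\nabla u=wu$, together with
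$$(\Delta+|u|^2)f=|\beta|^2,\qquad\nabla^*\nabla\beta=(2f-w-|u|^2-K)\beta .\tag{2.5}$$
An integration by parts gives
$$\|D\xi\|^2=\|\nabla\xi\|^2+\int\big(|u|^2|\xi|^2-b|\varphi|^2+K|\alpha|^2\big)-2\operatorname{Re}\langle\varphi,\gamma\alpha\rangle .\tag{2.6}$$

**Lemma 2.2.** *If $Q$ is negative definite on a finite-dimensional complex space $V$ of variations, then $\operatorname{ind}(A,u)\ge\dim_{\mathbb C}V$.*

*Proof.* The real quadratic form $\operatorname{Re}\langle\alpha\varphi,\beta\rangle$ changes sign under $\xi\mapsto i\xi$. Its positive and negative indices on $V$ are therefore equal, so it is non-positive on a real subspace of dimension $\dim_{\mathbb C}V$. By (2.4), $H\le Q$ on that subspace. ∎

**Convention.** Unless stated otherwise, $(A,u)$ is a non-minimal solution, and either $X$ is closed or $X=\mathbb R^2$ and $b$ is bounded. In the closed case, statements are asserted for $\varepsilon$ below a threshold. The threshold may depend on $X$ and on the parameters in the statement, but not on $L$ or $(A,u)$. Thus we may assume that $K>-\frac14$, and that balls of any prescribed radius are as close to Euclidean as we wish in normal coordinates. Constants and radii are independent of $X$, $\varepsilon$, $L$ and $(A,u)$.

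The next lemma is a variant of the maximum principle estimates of [JT]. We need $\beta$ to be bounded by $f$ alone, since $f$ may be far smaller than $w$.

**Lemma 2.3.** *We have $f>0$, $h>0$, $|\beta|\le\sqrt2f$ and $|\gamma|\le\sqrt2h$. Consequently $|u|,f,h\le1$, and*
$$|b|\le w,\qquad|\nabla u|\le2w\le 1,\qquad|df|\le\sqrt2\,|u|f,\qquad|dh|\le\sqrt2\,|u|h .\tag{2.7}$$

*Proof.* The consequences follow from $f+h=2w$ and (2.3). By symmetry we need only treat $f$ and $\beta$.

Suppose that $X$ is closed. Since $u\not\equiv0$, the maximum principle and (2.5) give $f\ge0$. If $f\equiv0$ then $\beta\equiv0$, which is excluded. Hence $f>0$ by the strong maximum principle.

Put $q=\beta/f$ and $r=|q|$. Equations (2.3) and (2.5) give
$$\nabla_-q=(r^2-1)u,\qquad\nabla^*\nabla q-2\nabla_{\operatorname{grad}\log f}\,q=\big(f(2-r^2)-w-K\big)q .$$
At a maximum point of $r$ it follows that
$$\tfrac12|u|^2(r^2-1)^2\le|\nabla q|^2\le\big(f(2-r^2)-w-K\big)r^2 .$$
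If $r^2\ge2$ there, then $(r^2-1)^2\ge r^2/2$, and so $-K\ge w+\frac14|u|^2\ge\frac14$. This is a contradiction.

Now let $X=\mathbb R^2$. The function $v=\max(|u|^2-1,0)$ satisfies $\Delta v+v^2\le0$ weakly. Comparison with the Keller–Osserman barrier $24R^2(R^2-|x-x_0|^2)^{-2}$ gives $v(x_0)\le24/R^2$ for all $R$. Thus $|u|\le1$. Interior estimates for $\nabla^*\nabla u=wu$, in Coulomb gauges on unit discs, then show that $\nabla u$ is bounded.

By (2.5), $\max(-f,0)$ is bounded and subharmonic, hence constant. The constant is zero because $u\not\equiv0$, and $f>0$ follows as before. Finally put $G=|\beta|-\sqrt2f$. Where $G>0$, Kato's inequality and (2.5) give
$$(\Delta+|u|^2)G\le-\sqrt2\,G|\beta|<0 .$$
So $\max(G,0)$ is bounded and subharmonic, and it cannot be a positive constant. Thus $G\le0$. ∎

**Lemma 2.4.** *Consider a sequence of solutions as above, on pointed surfaces converging smoothly to $\mathbb R^2$. In radial gauge a subsequence converges smoothly on compact sets to a solution on $\mathbb R^2$, which again satisfies (2.7).*

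*Proof.* By (2.7), $b$ and $db$ are bounded, so the connection forms are locally bounded in $C^1$. The equation $\nabla^*\nabla u=wu$ then bounds $u$ locally in $W^{2,p}$ for all finite $p$. By (2.3), $db$ is bilinear in $u$ and $\nabla u$. Iterating gives local bounds on all derivatives. ∎

**Lemma 2.5.** *Let $\rho\ge1$ and $0<t\le1$. Let $\Omega\subset X$ be a bounded open set such that every ball $B_\rho(x)$ with $x\in\Omega$ contains a point where $|u|>t$. Let $\Omega'$ be the $(\rho+1)$-neighbourhood of $\Omega$. Then every Lipschitz function $v$ satisfies*
$$\int_\Omega v^2\le C(\rho,t)\int_{\Omega'}\big(|dv|^2+|u|^2v^2\big).$$

*Proof.* Since $|u|$ is $1$-Lipschitz, $B_{\rho+1}(x)$ contains a ball of radius $t/2$ on which $|u|\ge t/2$. The Poincaré inequality gives the estimate with both integrals taken over $B_{\rho+1}(x)$. Now sum over a maximal $1$-separated set of points $x\in\Omega$. ∎

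We claim no novelty for the last lemma of this section. It is the instability argument of [NO, §4], for which those authors credit Cheng. Counting negative directions by a Fredholm index goes back to Taubes [T2].

**Lemma 2.6.** *The form $P$ is positive definite. If $X$ is closed, then $D$ has complex index $d$, and $\operatorname{ind}(A,u)\ge|d|+1$.*

*Proof.* If $P(\xi)=0$, then $\varphi=0$, $u\alpha=0$ and $\nabla_-\alpha=0$. Thus $\alpha$ is antiholomorphic and vanishes on an open set, so $\alpha=0$.

On a closed surface of genus $g$, Riemann–Roch shows that $D$ has index $(d+1-g)+(g-1)=d$. We may assume $d\ge0$. Since $(\beta,f)$ is a non-zero element of $\ker D^*$, we have $\dim\ker D\ge d+1$. On this kernel $Q=-P$, and Lemma 2.2 applies. ∎

## §3. The main result

We now prove Theorem B. The steps are

1. to show that $P$ controls the connection part of a variation;
2. to show that near each point where $f$ is not small there is either a negative direction of $Q$ or an approximate element of $\ker D^*$;
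3. to convert these into a lower bound for the index;
4. to bound the index from above.

### Step 1: A weighted estimate

Put $\hat\varphi=f^{1/2}\varphi$ and $\hat\alpha=f^{1/2}\alpha$, and define the density
$$e(\xi)=|\hat\varphi|^2+|\nabla\hat\alpha|^2+|u|^2|\hat\alpha|^2 .$$
Call a variation *admissible* if
$$\|\nabla\hat\alpha\|^2\le2\|\nabla_-\hat\alpha\|^2+\|u\hat\alpha\|^2 .$$
With $\kappa=\max(0,-\inf K)$, equation (2.1) gives
$$\|\nabla\hat\alpha\|^2\le\|\nabla_-\hat\alpha\|^2+\kappa\|\hat\alpha\|^2 .\tag{3.1}$$
On the plane, therefore, all variations are admissible.

For closed $X$, let $m$ be the number of eigenvalues of $\nabla_-^*\nabla_-$ on $T$ which are less than $\kappa$, counted with multiplicity. This number is unchanged by rescaling, and is zero if $K\ge0$. Let $\mathcal W$ consist of the variations for which $\hat\alpha$ is orthogonal to the corresponding eigensections. It has complex codimension $m$, and by (3.1) its elements are admissible.

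**Proposition 3.1.** *There is a universal constant $C_0$ such that $\int e(\xi)\le C_0P(\xi)$ for all admissible $\xi$.*

*Proof.* Write $\lambda=P(\xi)^{1/2}$ and $\mu=\|u\hat\alpha\|$. Put $\theta=\nabla_-f/(2f)$, so that $|\theta|\le|u|$ by (2.7). We have
$$\nabla_-\hat\alpha=\theta\hat\alpha-f^{1/2}D_2\xi-\bar u\hat\varphi .$$
Together with admissibility, this gives
$$\|\nabla_-\hat\alpha\|\le\mu+2\lambda,\qquad\|\nabla\hat\alpha\|\le3\mu+3\lambda .\tag{3.2}$$

Next let $\nu^2=\int|\nabla u|^2|\hat\alpha|^2$. Pairing the equation $\nabla^*\nabla u=wu$ with $|\hat\alpha|^2u$ gives $\nu^2\le\frac12\mu^2+2\nu\|\nabla\hat\alpha\|$. Hence
$$\nu\le\mu+2\|\nabla\hat\alpha\|\le7\mu+6\lambda .$$

Finally, substitute $u\alpha=D_1\xi-\nabla_+\varphi$ in one factor of $\mu^2$ and integrate by parts:
$$\mu^2=\langle u\hat\alpha,f^{1/2}D_1\xi\rangle+\langle\theta u\hat\alpha+\gamma\hat\alpha+u\nabla_-\hat\alpha,\ \hat\varphi\rangle .$$
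Therefore
$$\mu^2\le\lambda\big(2\mu+\sqrt2\,\nu+\|\nabla_-\hat\alpha\|\big)\le\lambda(13\mu+11\lambda).$$
So $\mu\le14\lambda$, and the result follows from (3.2). ∎

### Step 2: A local alternative

Fix $\eta=1/(4C_0)$.

**Definition 3.2.** Let $U\subset X$ be a ball.

1. $U$ is **unstable** if $Q(\xi)<0$ for some variation supported in $U$.
2. $U$ is **deficient** if, for $k=0$ or $k=1$, there are a complex $(k+1)$-dimensional space $Y_U$ of smooth sections of $(L\otimes T)\oplus\mathbb C$ supported in $U$, and $k$ complex linear functionals on variations, with the following property. Whenever the functionals vanish on $\xi$,
$$|\langle D\xi,y\rangle|^2\le\eta\,\|y\|^2\int_Ue(\xi)\qquad\text{for all }y\in Y_U .\tag{3.3}$$

**Proposition 3.3.** *For each $\delta>0$ there is a radius $R(\delta)$ such that every ball $B_{R(\delta)}(p)$ with $f(p)\ge\delta$ contains an unstable or a deficient ball.*

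We prove this after three lemmas. The first concerns regions where both $u$ and $h$ are small.

**Lemma 3.4.** *There are universal constants $\rho\ge1$ and $0<t\le1$ such that $B_\rho(x)$ is deficient whenever $h(x)\le t$ and $|u|\le t$ on $B_\rho(x)$.*

*Proof.* For the connection on $\mathbb C$ with $b=-\frac12$, in radial gauge, we have $\nabla_-=2\partial_z+\bar z/4$. This operator annihilates $e^{-|z|^2/8}$ and $\bar ze^{-|z|^2/8}$. Put $\sigma=\sqrt\eta/8$. Cutting off these two functions, we obtain a radius $\rho$ and a two-dimensional space $Y_0\subset C_c^\infty(\{|z|<\rho\})$ on which
$$\|(2\partial_z+\bar z/4)y\|\le\sigma\|y\| .$$

Trivialize $L$ and $T$ over $U=B_\rho(x)$ by radial parallel transport. By (2.7), $h\le te^{2\rho}$ on $U$. Also
$$b+\tfrac12=h+\tfrac12|u|^2,\qquad f=1-|u|^2-h .$$
If $t$ and $\varepsilon$ are small, then $f\ge\frac12$ on $U$, and the connection form of $L\otimes T$ is uniformly close to that of the model. Hence $\|\nabla_-y\|\le2\sigma\|y\|$ for $y\in Y_0$, regarded as a section of $L\otimes T$.

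Take $Y_U=\{(y,0):y\in Y_0\}$, and take as the functional the mean of $\hat\alpha$ over $U$ in our trivialization. The connection form of $T$ is small with $\varepsilon$. So if this mean vanishes, the Poincaré inequality gives $\|\hat\alpha\|_{L^2(U)}\le C\rho\|\nabla\hat\alpha\|_{L^2(U)}$. It follows that
$$|\langle D\xi,(y,0)\rangle|=|\langle u\alpha,y\rangle-\langle\varphi,\nabla_-y\rangle|\le\sqrt2\,(C\rho t+2\sigma)\,\|y\|\Big(\int_Ue(\xi)\Big)^{1/2}.$$
This implies (3.3) once $C\rho t\le\sqrt\eta/4$. ∎

We keep these values of $\rho$ and $t$. For $S\ge2$ we use a logarithmic cut-off $\chi_S$, equal to $1$ on $B_{\sqrt S}$ and supported in $B_S$, with $\|d\chi_S\|^2\le C/\log S$.

**Lemma 3.5.** *For each $\delta>0$ there is a radius $R_1$ with the following property. Suppose that $f(p)\ge\delta$, and that every $B_\rho(x)$ with $x\in B_{R_1}(p)$ contains a point where $|u|>t$. Then $U=B_{R_1+\rho+1}(p)$ is deficient.*

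*Proof.* Take $k=0$, and let $Y_U$ be spanned by $y=\chi\cdot(\beta,f)$, where $\chi=\chi_{R_1}$ is centred at $p$. By (2.7), $\|y\|\ge c\delta$ for a universal $c>0$. Since $D^*(\beta,f)=0$, we have $D^*y=(-\beta\nabla_-\chi,\ f\nabla_+\chi)$. Using Lemma 2.3, and then Lemma 2.5 with $v=|\hat\alpha|$, we get
$$|\langle D\xi,y\rangle|\le\sqrt2\int|d\chi|\,(|\hat\varphi|+|\hat\alpha|)\le\frac{C}{\sqrt{\log R_1}}\Big(\int_Ue(\xi)\Big)^{1/2}.$$
Here $C$ is independent of $R_1$, so (3.3) holds when $R_1$ is large. ∎

The last lemma uses the test variation of [C], cut off logarithmically (compare [Ba]).

**Lemma 3.6.** *For each $s>0$ there is a radius $R_2$ such that $B_{R_2}(x)$ is unstable whenever $f(x)\ge s$ and $h(x)\ge s$.*

*Proof.* Suppose not. Then there is a sequence of solutions, on pointed surfaces $(X_j,x_j)$ converging to the plane, such that $f(x_j),h(x_j)\ge s$ and $B_j(x_j)$ is not unstable. Lemma 2.4 gives a limit on $\mathbb R^2$ for which $Q\ge0$ on all variations. By (2.7), its functions $f$ and $h$ are everywhere positive.

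On the plane $T$ is trivial, and (2.3) says that $D(\gamma,h)=0$. Hence
$$Q\big(\chi_S\cdot(\gamma,h)\big)=\int|d\chi_S|^2(|\gamma|^2+h^2)-\int\chi_S^2f|\gamma|^2 .$$
The first term tends to zero as $S\to\infty$, so $\gamma\equiv0$. Now (2.3) gives $u\equiv0$ and shows that $b$ is constant. Since $f,h>0$, we have $|b|<\frac12$.

In this situation $Q(\varphi,0)=\|\nabla\varphi\|^2-\frac12\|\varphi\|^2$. But for a constant field $b$ on the plane, the bottom of the spectrum of $\nabla^*\nabla$ is $|b|$. So $Q$ takes negative values, which is a contradiction. ∎

*Proof of Proposition 3.3.* If Lemma 3.5 does not apply, then $|u|\le t$ on $B_\rho(x)$ for some $x\in B_{R_1}(p)$. If $h(x)\le t$, we use Lemma 3.4. Otherwise we use Lemma 3.6 with $s=\min(t,\delta e^{-2R_1})$, which is allowed by (2.7). Thus $R(\delta)=R_1+R_2+\rho+1$ will do. ∎

### Step 3: The index bounds the energy

In the remainder of this section $X$ is closed, and oriented so that $d\ge0$.

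**Lemma 3.7.** *For every $\delta>0$,*
$$E-2\pi d\le6\delta E+\int_{\{f\ge\delta\}}(f^2+|\beta|^2).$$

*Proof.* We have $\|\nabla u\|^2=\int w|u|^2$, and therefore
$$\int f\le\int w=\|\nabla u\|^2+2\|w\|^2\le2E .$$
Where $f<\delta$ we have $f^2+|\beta|^2\le3\delta f$. Now use (2.2). ∎

**Theorem 3.8.** *There is a universal constant $C$ such that $E\le C(\operatorname{ind}(A,u)+m)$.*

*Proof.* Let $R=R(\frac1{12})$. Choose a maximal $2R$-separated subset of $\{f\ge\frac1{12}\}$, and let $n$ be its cardinality. The balls of radius $2R$ about these points cover $\{f\ge\frac1{12}\}$, so Lemma 3.7 gives
$$E\le C(d+n).\tag{3.4}$$
The balls of radius $R$ are disjoint. By Proposition 3.3 we obtain $n_1$ unstable balls and $n_2$ deficient balls, all disjoint, with $n_1+n_2=n$. Lemma 2.2 gives $\operatorname{ind}(A,u)\ge n_1$.

Denote the deficient balls by $U_j$, and put $Y=\bigoplus Y_{U_j}$. Since $D$ is elliptic of index $d$,
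$$\dim D^{-1}(Y)\ge d+\dim Y .$$
Let $V$ be the subspace of $D^{-1}(Y)\cap\mathcal W$ on which the functionals of all the $U_j$ vanish. Each ball contributes one more dimension to $Y$ than it has functionals. Hence $\dim V\ge d+n_2-m$.

Take $\xi\in V$ and write $D\xi=\sum y_j$ with $y_j\in Y_{U_j}$. The supports are disjoint, so $\langle D\xi,y_j\rangle=\|y_j\|^2$. By (3.3), $\|y_j\|^2\le\eta\int_{U_j}e(\xi)$. Summing and applying Proposition 3.1, we find
$$\|D\xi\|^2\le\eta C_0P(\xi)=\tfrac14P(\xi).$$
Thus $Q\le-\frac12P$ on $V$, and Lemmas 2.2 and 2.6 give $\operatorname{ind}(A,u)\ge d+n_2-m$. Adding the two bounds yields $d+n\le2\operatorname{ind}(A,u)+m$. The theorem follows from (3.4). ∎

### Step 4: The energy bounds the index

This step is a standard eigenvalue count.

**Theorem 3.9.** *There is a universal constant $C$ such that $\operatorname{ind}(A,u)\le CE$.*

*Proof.* For a real function $\chi$, the infinitesimal gauge transformation $\xi_\chi=(i\chi u,-i\nabla_+\chi)$ lies in the null space of $H$. It satisfies $D_2\xi_\chi=-i(\Delta+|u|^2)\chi$. As $\Delta+|u|^2$ is invertible, we may compute the index on the variations with $\operatorname{Im}D_2\xi=0$. For these, (2.4), (2.6) and Lemma 2.3 give
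$$H(\xi)\ge\|\nabla\xi\|^2+\int(\tfrac34-6w)|\xi|^2\ge\|\nabla\xi\|^2-3\int_{\{w\ge1/8\}}|\xi|^2 .$$

Cover $\{w\ge\frac18\}$ by the balls of radius $r\le1$ about a maximal $r$-separated subset. Their overlap is universally bounded. Since $|dw|\le2w$, each ball carries energy at least $cr^2$, so there are at most $CE/r^2$ of them.

In radial gauge on each ball the connection forms are $O(r)$. If $r$ is small and $\xi$ has mean zero there, then $\int_{B_r}|\xi|^2\le Cr^2\int_{B_r}|\nabla\xi|^2$. For a small universal $r$ we conclude that $H\ge0$ on a subspace defined by four real linear conditions per ball. ∎

This completes the proof of Theorem B.

## §4. Solutions of bounded index

We use two facts about solutions of finite energy on $\mathbb R^2$.

**(a)** ([T1], [JT]) Every such solution is a vortex or an antivortex. Its energy is $2\pi N$ for an integer $N\ge0$, and $w\to0$ at infinity.

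**(b)** ([W], [St]) For a vortex of energy $2\pi N$, the $L^2$ kernel of $D$ has complex dimension $N$.

On the plane, $-D^*$ is the operator $D$ of the opposite orientation. So for an antivortex, (b) describes the kernel of $D^*$.

**Theorem 4.1.** *Under the hypotheses of Theorem C, the energies $E_n=E_{\varepsilon_n}(A_n,u_n)$ satisfy*
$$2\pi|d|+4\pi\le\liminf E_n\le\limsup E_n\le4\pi I-2\pi|d| .$$

*Proof.* Assume $d\ge0$. By Theorem 3.8, $E_n\le\Lambda$ for some $\Lambda$. It suffices to treat a subsequence along which $E_n$ converges. Constants in this proof may depend on $\Lambda$, and $n$ is taken large.

Where $|u|\le\frac12$ we have $w\ge\frac38$. Hence every ball of some fixed radius contains a point where $|u|>\frac12$, and Lemma 2.5 gives
$$\|v\|^2\le C_1\big(\|dv\|^2+\|uv\|^2\big).\tag{4.1}$$
Apply this with $v=|\hat\alpha|$. By (3.1), all variations are admissible as soon as $\kappa C_1\le\frac12$. Proposition 3.1 and (4.1) then give
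$$\int f|\xi|^2\le C_2P(\xi)\qquad\text{for all }\xi .\tag{4.2}$$
Taking $v=f$ in (4.1) and using (2.5), we also find $\|f\|^2\le C_1\int f|\beta|^2\le2C_1\int f^3$. Thus $\max f\ge1/(2C_1)$.

Fix $0<\delta\le1/(2C_1)$. By (2.2) and (2.7), the non-empty set $\{f\ge\delta\}$ is covered by a bounded number of unit balls. After passing to a subsequence, it lies within a bounded distance of points $p_n^1,\dots,p_n^J$ belonging to it, whose mutual distances tend to infinity. Here $J\ge1$.

By Lemma 2.4 we may assume that the solutions converge around each $p_n^j$ to a planar solution of finite energy. This limit satisfies
$$f(x)\ge\delta e^{-\sqrt2|x|}.\tag{4.3}$$
By (a) it is an antivortex of energy $2\pi N_j$ with $N_j\ge1$. For an antivortex, $f^2+|\beta|^2$ is twice the energy density. Putting $N=\sum N_j$, we deduce from (2.2) and Lemma 3.7 that
$$4\pi\le 4\pi N\le\lim E_n-2\pi d\le4\pi N+6\delta\Lambda .\tag{4.4}$$

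We claim that $I\ge d+N$. Let $Z_j$ be the $L^2$ kernel of $D^*$ for the $j$-th limit. It has dimension $N_j$ by (b). Formula (2.6) for the opposite orientation shows that $DD^*=\nabla^*\nabla+1+O(w)$. Elements $y\in Z_j$ tend to zero at infinity by elliptic estimates. Kato's inequality and the maximum principle therefore give $|y(x)|\le Ce^{-0.9|x|}\|y\|$.

Let $\zeta_S$ be a cut-off with bounded gradient, equal to $1$ on $B_S$ and supported in $B_{S+1}$. By (4.3),
$$\int f^{-1}|D^*(\zeta_Sy)|^2\le C\delta^{-1}S\,e^{(\sqrt2-1.8)S}\|y\|^2 ,$$
and the coefficient tends to zero as $S\to\infty$. Fix $S$ large and transplant the spaces $\zeta_SZ_j$ to $X$. For large $n$ their supports are disjoint, and their sum is a space $Y$ of dimension $N$ on which
$$\int f^{-1}|D^*y|^2\le\frac{\|y\|^2}{4C_2}.$$

If $D\xi=y\in Y$, then (4.2) gives $\|y\|^2=\langle\xi,D^*y\rangle\le\frac12P(\xi)^{1/2}\|y\|$. So $Q\le-\frac12P$ on $D^{-1}(Y)$, which has dimension at least $d+N$. The claim follows from Lemma 2.2.

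By (4.4) we now have $\lim E_n\le4\pi I-2\pi d+6\delta\Lambda$, and $\delta$ can be taken arbitrarily small. ∎

When $I=|d|+1$ the two bounds in Theorem 4.1 coincide. The next proposition therefore completes the proof of Theorem C. It uses the Morse theoretic setting of [NO].

**Proposition 4.2.** *If $X$ is closed of genus $g>|d|$ and $\varepsilon$ is small, then the bundle of degree $d$ carries a non-minimal solution of index $|d|+1$.*

*Proof.* Assume $d\ge0$. Let $\mathcal B$ be the Hilbert manifold of $L^2_1$ pairs in Coulomb gauge, modulo based harmonic gauge transformations. It is a Hilbert space bundle over the Jacobian torus. The map $\mathcal B\to\operatorname{Pic}^d(X)$, which sends a pair to the holomorphic structure defined by $A$, is a homotopy equivalence.

On $\mathcal B$ the functional $E$ is smooth and has Fredholm Hessians, and it satisfies the Palais–Smale condition [N]. For small $\varepsilon$ its minimum set $\mathcal V$ is a circle bundle over $\operatorname{Sym}^dX$ [B], and is a non-degenerate critical manifold [NO, Appendix]. Hence $\{E\le a\}$ deformation retracts onto $\mathcal V$, where $a$ is a regular value slightly larger than $2\pi d$. For fixed $\varepsilon$ the critical values are bounded, by (2.7) and because $b$ is constant when $u\equiv0$. So $\mathcal B$ deformation retracts onto $\{E\le a'\}$ for large $a'$.

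The map $\mathcal V\to\operatorname{Pic}^d(X)$ factors through the Abel–Jacobi map of $\operatorname{Sym}^dX$. Since $d+1\le g$, the torus $\operatorname{Pic}^d(X)$ has a non-zero holomorphic $(d+1)$-form. Its cohomology class is non-zero, while its pull-back to $\operatorname{Sym}^dX$ vanishes for dimensional reasons. Thus $H^{d+1}(\mathcal B,\mathcal V;\mathbb C)\ne0$.

For a smooth Palais–Smale functional with Fredholm Hessians, non-zero relative homology in degree $k$ between two regular sublevel sets forces a critical point of index at most $k$ between those levels ([MP], [LS]). We obtain a solution with $E>2\pi d$ and index at most $d+1$.

It remains to exclude $u\equiv0$. In that case $A$ has constant curvature, and in the unscaled metric $H(\varphi,0)=\|\nabla\varphi\|^2-\|\varphi\|^2/(2\varepsilon^2)$. Such connections form a compact set modulo gauge, so their indices tend to infinity uniformly as $\varepsilon\to0$. Our solution is therefore non-minimal, and by Lemma 2.6 its index is $d+1$. ∎

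**Theorem 4.3 (Theorem D).** *A non-minimal solution on $\mathbb R^2$ with $b$ bounded has infinite Morse index.*

*Proof.* Suppose that the index $I$ is finite, and let $Z$ be the $L^2$ kernel of $D^*$. The form $Q$ of the opposite orientation is
$$Q'(y)=\|D^*y\|^2-\int h|y_1|^2 .$$
For non-zero $y\in Z$ we have $y_1\not\equiv0$, as in Lemma 2.6. With the cut-offs $\zeta_S$ used above, $Q'(\zeta_Sy)\to-\int h|y_1|^2<0$. Applying Lemma 2.2 to finite-dimensional subspaces of $Z$, cut off in this way, we get $\dim Z\le I$.

Suppose that there are $n_2$ disjoint deficient balls $U_j$, and put $Y=\bigoplus Y_{U_j}$. The images under $D$ of variations are dense in $Z^\perp$. So there is a linear map $y\mapsto\xi_y$ from $Y\cap Z^\perp$ to variations with
$$\|D\xi_y-y\|\le\tfrac1{10}\|y\| .$$
This map is injective. The functionals of the $U_j$ all vanish on $\xi_y$ for $y$ in a subspace of dimension at least $n_2-I$. For such $y$, inequality (3.3), Cauchy–Schwarz and Proposition 3.1 give
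$$\tfrac9{10}\|y\|^2\le|\langle D\xi_y,y\rangle|\le\tfrac12P(\xi_y)^{1/2}\|y\| .$$
Hence $\|D\xi_y\|\le\frac{11}{18}P(\xi_y)^{1/2}$, and so $Q(\xi_y)<0$ when $y\ne0$. By Lemma 2.2, $n_2\le2I$.

There are also at most $I$ disjoint unstable balls. By Proposition 3.3, a $2R(\delta)$-separated subset of $\{f\ge\delta\}$ therefore has at most $3I$ points. Thus $\{f\ge\delta\}$ is bounded for every $\delta>0$. The same holds for $h$, and so $w\to0$ at infinity.

By (2.5) for both orientations, $(\Delta+|u|^2)w=|\nabla u|^2\le4w^2$. Outside a compact set we thus have $\Delta w+\frac14w\le0$, and the maximum principle gives $w\le Ce^{-|x|/2}$ for some $C$. By (2.7) the energy density is at most $6w^2$, so the energy is finite. This contradicts (a). ∎

**Remark.** Vortices must be excluded from Theorem B, since they have index zero and energy $2\pi|d|$. Theorem D needs $u\not\equiv0$, since a constant field $b>\frac12$ with $u\equiv0$ is stable. Its conclusion cannot be strengthened to finiteness of the energy, because a vortex of positive degree on a flat torus lifts to a stable solution on the plane.

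## References

[B] S. B. Bradlow, *Vortices in holomorphic line bundles over closed Kähler manifolds*, Comm. Math. Phys. 135 (1990).

[Ba] M. Badran, *Stable solutions in the abelian Higgs model*, arXiv:2609.11647.

[BL] J.-P. Bourguignon and H. B. Lawson, *Stability and isolation phenomena for Yang–Mills fields*, Comm. Math. Phys. 79 (1981).

[C] D. R. Cheng, *Stable solutions to the abelian Yang–Mills–Higgs equations on $S^2$ and $T^2$*, arXiv:2007.10968.

[CKM] O. Chodosh, D. Ketover and D. Maximo, *Minimal hypersurfaces with bounded index*, Invent. Math. 209 (2017).

[GP] O. García-Prada, *A direct existence proof for the vortex equations over a compact Riemann surface*, Bull. London Math. Soc. 26 (1994).

[JT] A. Jaffe and C. H. Taubes, *Vortices and Monopoles*, Birkhäuser, 1980.

[LS] A. C. Lazer and S. Solimini, *Nontrivial solutions of operator equations and Morse indices of critical points of min-max type*, Nonlinear Anal. 12 (1988).

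[MP] A. Marino and G. Prodi, *Metodi perturbativi nella teoria di Morse*, Boll. Un. Mat. Ital. (4) 11 (1975).

[N] Á. Nagy, *Irreducible Ginzburg–Landau fields in dimension 2*, J. Geom. Anal. 28 (2018).

[NO] Á. Nagy and G. Oliveira, *Nonminimal solutions to the Ginzburg–Landau equations on surfaces*, arXiv:2103.05613.

[PS] A. Pigati and D. Stern, *Minimal submanifolds from the abelian Higgs model*, Invent. Math. 223 (2021).

[St] D. Stuart, *Dynamics of abelian Higgs vortices in the near Bogomolny regime*, Comm. Math. Phys. 159 (1994).

[T1] C. H. Taubes, *On the equivalence of the first and second order equations for gauge theories*, Comm. Math. Phys. 75 (1980).

[T2] C. H. Taubes, *Stability in Yang–Mills theories*, Comm. Math. Phys. 91 (1983).

[W] E. J. Weinberg, *Multivortex solutions of the Ginzburg–Landau equations*, Phys. Rev. D 19 (1979).

[WW] K. Wang and J. Wei, *Finite Morse index implies finite ends*, Comm. Pure Appl. Math. 72 (2019).
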